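\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\PSym}{P^{\mathrm{Sym}}_{\infty,p}}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diag}{Diag}

\begin{document}
\title{Distribution of sandpile groups of giant components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$, and let $q=q_n$ be bounded away from $1$ with $nq\to\lambda\in(1,\infty]$. We determine the limiting distribution of the Sylow $p$-subgroup of the sandpile group of the giant component of $G(n,q)$. This was known for $nq\geq c\log n$ with $c>1$, where the graph is connected. For $\lambda=\infty$ the limit is the one that Wood found for dense graphs, however slowly $nq$ grows. For finite $\lambda$ it is a new distribution, coming from a Haar-random symmetric matrix deformed by a Poisson process of short cycles. In particular, we obtain a closed formula for the probability that $p$ divides the number of spanning trees of the giant component.

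For finite $\lambda$, moments of the sandpile group diverge exponentially. Singhal met a similar divergence for dense bipartite graphs. We discard the graphs responsible and evaluate the character sums on those that remain. The main difficulty is to prove, for every $\lambda>1$, that the discarded graphs are rare.
\end{abstract}

\maketitle

\section{Introduction}

The Laplacian $L$ of a finite simple graph $\Gamma$ acts on functions on the vertices by
\[
(LF)(u)=\sum_{w\sim u}\big(F(u)-F(w)\big).
\]
If $\Gamma$ is connected, removing the row and column of any one vertex leaves a nonsingular integer matrix. Its cokernel is the \emph{sandpile group}, whose order is the number of spanning trees. For a general graph, we write $S_\Gamma$ for the sandpile group of the largest component. A prime $p$ is fixed throughout, and $(S_\Gamma)_p$ is the Sylow $p$-subgroup.

For a finite abelian $p$-group $G$, put
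\[
\PSym(G)=\frac{|\{\text{perfect symmetric pairings }G\times G\to\mathbb{C}^\times\}|}{|G|\,|\Aut(G)|}\prod_{i\geq0}(1-p^{-1-2i}).
\]
Wood \cite{Wood} proved the following for the Erd\H{o}s--R\'enyi graph $G(n,q)$ with $q$ fixed. Jung, Lee and Yu recently extended it to the stated range.

\begin{theorem}\cite[Theorem 1.7]{JLY}\label{thm:JLY}
Let $c>1$ and $\frac{c\log n}{n}\leq q\leq 1-\frac{c\log n}{n}$. Then $\PP[(S_{G(n,q)})_p\cong G]\to\PSym(G)$ for every finite abelian $p$-group $G$.
\end{theorem}

Below $\log n/n$ the graph is disconnected. It still has a giant component as long as $nq$ stays above $1$, and one can ask for the distribution of the sandpile group of that component. We answer this in the whole strictly supercritical range.

\begin{theorem}\label{thm:main}
For each $\lambda\in(1,\infty]$ there is a probability measure $P_{\lambda,p}$ on finite abelian $p$-groups with the following property. If $nq\to\lambda$ and $\limsup q<1$, then for every $G$,
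\[
\lim_{n\to\infty}\PP[(S_{G(n,q)})_p\cong G]=P_{\lambda,p}(G).
\]
Moreover, $P_{\lambda,p}=\PSym$ if and only if $\lambda=\infty$.
\end{theorem}

Thus the threshold for universality is $nq\to\infty$, far below the connectivity threshold. For finite $\lambda$, define $\mu\in(0,1)$ by $\mu e^{-\mu}=\lambda e^{-\lambda}$, and put $\xi=\lambda-\mu$. Then
\begin{equation}\label{eq:dual}
\lambda=\frac{\xi}{1-e^{-\xi}},\qquad \lambda\mu=\Big(\frac{\xi/2}{\sinh(\xi/2)}\Big)^2<1.
\end{equation}

\begin{theorem}\label{thm:rank}
Suppose $nq\to\lambda\in(1,\infty)$, and let
\[
\nu=\frac12\log\frac{1-\mu^p}{1-\lambda\mu^{p-1}}-\mathbf{1}_{p=2}\,\frac{\xi\mu}{2}.
\]
The rank of $(S_{G(n,q)})_p$ converges in distribution to the sum of a Poisson variable of mean $\nu$ and the rank of an independent group with law $\PSym$. In particular, the probability that $p$ does not divide the number of spanning trees of the giant component tends to
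\[
e^{-\nu}\prod_{i\geq0}(1-p^{-1-2i}).
\]
\end{theorem}

\subsection{Random matrix model}

A \emph{type} is a nonempty sequence $\ell=(\ell_1,\dots,\ell_b)$ of positive multiples of $p$ whose sum $|\ell|$ is at least $3$. Write $d(\ell)=\gcd(\ell_1,\dots,\ell_b)$. For finite $\lambda$, let $\Pi$ be the Poisson process on types in which $\ell$ has intensity
\[
\frac1{2b}\prod_{i=1}^b\xi\mu^{\ell_i-1}.
\]
For $\lambda=\infty$, let $\Pi$ be empty. Summing over multiples of $p$ gives $\sum_{p\mid j}\xi\mu^{j-1}=\xi\mu^{p-1}/(1-\mu^p)<1$. Summing then over $b$, and removing the sequence $(2)$ when $p=2$, shows that the total intensity is $\nu$.

Given types $\ell^1,\dots,\ell^k$ and an integer $K$, let $Z$ be a Haar-random symmetric matrix of size $k+K$ over $\Z_p$, and set
\[
\Lambda=\Diag(|\ell^1|,\dots,|\ell^k|,0,\dots,0),\qquad D=\Diag(d(\ell^1),\dots,d(\ell^k),1,\dots,1),
\]
\[
\MM_K=\Lambda+DZD.
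\]
Unless stated otherwise, the types are the points of $\Pi$.

\begin{theorem}\label{thm:model}
As $K\to\infty$, the law of $\Coker(\MM_K)$ converges to a probability measure $P_{\lambda,p}$ on finite abelian $p$-groups. If $nq\to\lambda\in(1,\infty]$ and $\limsup q<1$, then the law of $(S_{G(n,q)})_p$ converges to $P_{\lambda,p}$.
\end{theorem}

Clancy, Kaplan, Leake, Payne and Wood \cite{CKLPW} showed that the cokernel of a Haar-random symmetric $K\times K$ matrix over $\Z_p$ converges in law to $\PSym$. Hence $P_{\infty,p}=\PSym$. Modulo $p$, the matrix $\MM_K$ is the direct sum of a $k\times k$ zero block and a uniform symmetric block. Since $\nu>0$ for finite $\lambda$, Theorem~\ref{thm:model} implies Theorems~\ref{thm:main} and~\ref{thm:rank}.

\subsection{Previous results}

Limiting distributions of sandpile groups are also known for random regular graphs, by M\'esz\'aros \cite{Mes}, and for dense bipartite graphs at odd primes, by Singhal \cite{Sin}. Nguyen and Wood \cite{NW} found the probability that the sandpile group of a dense random graph is cyclic. In all these results the graph is connected with high probability. Wood \cite{WoodICM} raised the question of how far universality extends to sparse models. For the giant component, Lyons, Peled and Schramm \cite{LPS} studied the exponential growth rate of $|S_\Gamma|$. We know of no earlier result on its Sylow subgroups when the average degree is bounded.

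The closest results at bounded average degree concern the adjacency matrix. Van der Hofstad, M\"uller and Zhu \cite{HMZ} computed its rank over any field up to $o(n)$. Glasgow, Kwan, Sah and Sawhney \cite{GKSS} computed its real rank exactly for $\lambda\neq e$, with a correction from a Poisson number of ``special cycles''. We borrow that term, and also the use of a few vertices of high degree as a source of randomness \cite{FKSS,GKSS}. The pinning in Section~\ref{sec:corank} comes from Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien \cite{CEGHR}, and its two-sided form from \cite{HMZ}. The decoupling in Section~\ref{sec:good} goes back to Costello, Tao and Vu \cite{CTV}.

\section{Strategy}

Wood's method writes a moment of $S_\Gamma$ as a sum, over group-valued functions $F$, of the probability that $LF=0$. It expands this probability in characters and then recovers the distribution from the moments. For finite $\lambda$ the method cannot start, because the moments diverge (Section~\ref{sec:raw}).

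Singhal \cite{Sin,SinDir} met the same problem for dense bipartite graphs. His idea is that the divergence is carried by an unlikely set of graphs, which can be thrown away before the character sums are evaluated. There, the unlikely graphs are those in which the vertices on one side with degree divisible by $p$ outnumber the other side. The analogue here is a set $B$ of vertices that is outnumbered by the adjacent trees of $\Gamma-B$ on which $L$ is singular modulo $p$.

Our argument also discards an unlikely set of graphs, but differs in two ways. First, the obstruction is no longer visible in the degrees, and most of our work goes into showing that it is unlikely. Second, by Theorem~\ref{thm:rank} the $\Hom(\cdot,\F^r)$-moment of $P_{\lambda,p}$ exceeds that of $\PSym$ by the factor $\exp(\nu(p^r-1))$, so Wood's uniqueness theorem does not apply. We instead use the restricted character sums to find the law of a presentation matrix of bounded size.

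By Theorem~\ref{thm:JLY} and passing to subsequences, we assume that $\lambda_n:=nq\leq2\log n$. We write whp for ``with probability tending to $1$'', and $o(\cdot)$ is meant in probability for random quantities. Let $V_0$ be the vertex set of the giant component of $\Gamma=G(n,q)$. Then $|V_0|=(\rho+o(1))n$, where $\rho=\xi/\lambda$, or $\rho=1$ if $\lambda=\infty$. We use standard facts about small components and subgraph counts from \cite[Chapters 3 and 5]{JLR}.

The letter $J$ always denotes a set of at most $\log^2n$ vertices, independent of $\Gamma$, and we put
\[
M=L+\Diag(\mathbf{1}_J).
\]

\subsection{Special cycles}

Let $C$ be a cycle in the giant component. A \emph{branch vertex} of $C$ is a vertex of degree at least $3$ in the $2$-core of $\Gamma$. The branch vertices cut $C$ into \emph{arcs}. Let $\Omega_C$ consist of the other vertices of $C$ together with the trees hanging from them.

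\begin{definition}
The cycle $C$ is \emph{special} if it has a branch vertex, every arc has length divisible by $p$, and $|C\cup\Omega_C|\leq\log n$. Its type is the sequence of arc lengths, read from a random branch vertex in a random direction. We write $\Sigma$ for the set of vertices on special cycles.
\end{definition}

For special $C$, define an integer-valued function $f_C$ supported on $\Omega_C$. Along an arc of length $\ell_i$ it takes the values $0,1,\dots,\ell_i-1,0$, and it is constant on each hanging tree, root included. Then $Lf_C$ equals $\ell_i$ at the last interior vertex of that arc, equals $-\ell_i$ at its final vertex, and vanishes away from such vertices. So if $C$ has type $\ell$, then
\begin{equation}\label{eq:fC}
h_C:=Lf_C/d(\ell)\ \text{ is integral},\qquad \langle f_C,Lf_C\rangle=\sum_i\ell_i^2-|\ell|.
\end{equation}
In particular $Lf_C\equiv0\pmod p$.

\begin{proposition}\label{prop:cycles}
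The types of the special cycles converge in distribution to $\Pi$, and $\sum_C|C\cup\Omega_C|$ is bounded in probability. Whp the sets $C\cup\Omega_C$ are disjoint from each other and from $J$.
\end{proposition}

\begin{proposition}\label{prop:sparse}
There is $\delta=\delta(\lambda,p)>0$ such that whp the following holds. If $F:V_0\to\F$ has at most $\delta n$ nonzero values and $LF=0$ outside $J\cup\Sigma$, then $F$ is supported on $\bigcup_C\Omega_C$.
\end{proposition}

\subsection{Good subset of graphs}

The next result says that the graphs which inflate the moments are rare.

\begin{proposition}\label{prop:corank}
For every $\epsilon>0$ there is $r_0=r_0(\epsilon,\lambda,p)$ such that, for all large $n$, the restriction of $M$ to $V_0$ has corank at most $r_0$ over $\F$ with probability at least $1-\epsilon$.
\end{proposition}

From these three propositions we construct the good subset and compute on it.

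\begin{proposition}\label{prop:good}
Fix $R=\Z/p^a\Z$ and $\epsilon>0$. For every sufficiently large $K$ there are a random graph $\Gamma^+$, an induced subgraph $\Gamma$ distributed as $G(n-K-1,q)$, and an event $\EE$ with the following properties.
\begin{enumerate}
\item The isomorphism classes of $\Gamma^+$ and $G(n,q)$ are at total variation distance $o(1)$.
\item $\liminf_n\PP[\EE]\geq1-\epsilon$.
\item Conditionally on $\EE$ and $\Gamma$, the law of $S_{\Gamma^+}\otimes R$ is within $\epsilon$ in total variation of that of $\Coker(\MM_K)\otimes R$, where $\MM_K$ is built from the types of the special cycles of $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:model} assuming Propositions~\ref{prop:cycles} and~\ref{prop:good}]
For all large $K$, the two propositions give
\[
\limsup_{n\to\infty}d_{\mathrm{TV}}\big(S_{G(n,q)}\otimes R,\ \Coker(\MM_K)\otimes R\big)\leq2\epsilon.
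\]
So the laws of $\Coker(\MM_K)\otimes R$ form a Cauchy sequence, and those of $S_{G(n,q)}\otimes R$ have the same limit. If $p^{a-1}G=0$, then a finitely generated $\Z_p$-module is isomorphic to $G$ exactly when its tensor product with $R$ is. Hence the two probabilities of being isomorphic to $G$ converge to a common limit.

It remains to check that $|\Coker(\MM_K)|$ is tight. Condition on $\Pi$, and let $Z_0$ and $X$ be the diagonal blocks of $Z$ of sizes $k$ and $K$. Then
\[
\det\MM_K=(\det D)^2\det X\,\det(Z_0+Z_1),
\]
where $Z_1$ is a symmetric matrix over $\mathbb{Q}_p$ independent of $Z_0$. The valuation of $\det X$ is tight by \cite{CKLPW}. The $j$th leading minor of $Z_0+Z_1$ is an affine function of the $j$th diagonal entry of $Z_0$, whose slope is the previous minor. So its valuation exceeds the previous one by $u$ or more with probability at most $p^{-u}$. This proves tightness.
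\end{proof}

\section{Sparse harmonic functions}\label{sec:sparse}

In this section we prove Propositions~\ref{prop:cycles} and~\ref{prop:sparse}. Let $\delta'$ be a small positive constant if $\lambda<\infty$, and let $\delta'=\lambda_n^{-7}$ if $\lambda=\infty$. Define $\mu_n\in(0,1)$, $\kappa$ and $\Theta$ by
\[
\mu_ne^{-\mu_n}=\lambda_ne^{-\lambda_n(1-\delta')},\qquad \kappa=\lambda_n\mu_n,\qquad \Theta=\frac{p^2\lambda_n^2}{1-\kappa}.
\]
By \eqref{eq:dual} we can choose $\delta'$ so that, for large $n$, $\kappa$ is bounded away from $1$ and $4e^2\Theta\,\delta'^{1/3}\leq\frac14$. If $\lambda=\infty$, then $\kappa\to0$. Recall that the generating function $\sum_jj^{j-1}x^j/j!$ of rooted trees equals $\mu_n$ at $x=\mu_ne^{-\mu_n}$.

\begin{definition}
A \emph{thin path} is a path, possibly closed, with a residue class modulo $p$ and a rooted tree attached at each interior vertex whose position lies outside that class. The trees may be trivial, and their vertices, roots included, are called \emph{sealed}. A \emph{thin cycle} is a cycle of length divisible by $p$ with such a tree at each position not divisible by $p$. A \emph{thin network} is obtained by substituting thin paths for the edges of a nonempty multigraph without isolated vertices, in which every vertex outside $J$ has degree at least $3$.

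A thin cycle or network \emph{occurs} in $\Gamma$ if it is a subgraph with at most $\delta'n$ vertices and at most $\delta'n$ edges, and no sealed vertex has a neighbour outside it.
\end{definition}

\begin{lemma}\label{lem:thin}
The expected number of thin cycles of length $j$ that occur is at most $\kappa^{j/p}$. Whp no thin network occurs.
\end{lemma}

\begin{proof}
If there are $u$ sealed vertices, they have no outside neighbour with probability at most $e^{-\lambda_n(1-\delta')u}$. So in a first moment count, an unsealed interior vertex and the edge before it contribute a factor $\lambda_n$. A sealed interior vertex, its tree and the edge before it contribute at most $\mu_n$. Any $p$ consecutive positions contribute at most $\lambda_n\mu_n^{p-1}\leq\kappa$. This proves the first claim, and shows that all thin paths between two given vertices together contribute at most $\Theta/n$.

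Consider multigraphs with $m\leq\delta'n$ edges and $v$ vertices outside $J$, so that $v\leq2m/3$. Their vertices in $J$ can be chosen in at most $N_m=\min\{2^{|J|},(|J|+1)^{2m}\}$ ways. The expected number of corresponding networks is at most
\[
N_m\frac{n^v}{v!}\,\frac{(4m^2\Theta/n)^m}{m!}\leq N_m(4e^2\Theta)^m\Big(\frac mn\Big)^{m-v}\leq N_m\Big(4e^2\Theta\Big(\frac mn\Big)^{1/3}\Big)^m.
\]
This is at most $n^{-m/4}$ for $m\leq\log^2n$, and at most $2^{-m}$ for larger $m$. The sum over $v$ and $m$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cycles}]
Every special cycle gives a thin cycle. By Lemma~\ref{lem:thin}, whp there are none if $\lambda=\infty$. If $\lambda<\infty$, the greatest length of a thin cycle is bounded in probability, so we need only consider cycles of bounded length. These are disjoint whp.

Condition on the presence of finitely many given disjoint cycles. The graph on the other vertices has a giant component with $(\rho+o(1))n$ vertices. Each cycle vertex has a neighbour in it with probability $\rho+o(1)$, asymptotically independently. Whp the remaining neighbours lie in distinct tree components, whose sizes are bounded in probability. Thus whp the branch vertices are those with a neighbour in that giant component, and $|\Omega_C|$ is bounded in probability.

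The expected number of rooted oriented cycles of type $(\ell_1,\dots,\ell_b)$ therefore tends to $\lambda^{|\ell|}\rho^b(1-\rho)^{|\ell|-b}=\xi^b\mu^{|\ell|-b}$, and each cycle has $2b$ such rootings. The joint factorial moments factor in the same way, which gives convergence to $\Pi$. The sets $C\cup\Omega_C$ avoid $J$ whp by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
We first shrink the support when $\lambda=\infty$, in which case $\Sigma=\emptyset$ whp. Fix $F$ with support of size $u\leq\delta n$, and a vertex $z$ outside $J$ and the support. Choose $\min\{u,\lfloor1/q\rfloor\}$ vertices of the support. Whatever the other edges at $z$ are, one of the events ``no chosen vertex is adjacent to $z$'' and ``exactly one is'' forces $LF(z)\neq0$. So $LF(z)\neq0$ with probability at least $\min\{1,uq\}/4$, independently over $z$. Hence $LF=0$ outside $J$ with probability at most $\exp(-\min\{n,u\lambda_n\}/8)$. There are at most $(epn/u)^u$ such functions. For small $\delta$, a union bound shows that whp only $u\leq ne^{-\lambda_n/10}$ is possible.

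Now let $\lambda$ be arbitrary and let $F$ be as in the statement. Let $\mathcal{F}$ consist of $F$ and the reductions modulo $p$ of all the $f_C$. Let $U$ be the union of their supports, and let $\Gamma'$ be the graph formed by the edges meeting $U$. It has at most $(|U|\sum_v\deg(v)^2)^{1/2}$ edges. Whp $\sum_v\deg(v)^2\leq3\lambda_n^3n$, so for small $\delta$ the graph $\Gamma'$ has at most $\delta'n$ vertices and edges. It contains every special cycle. Every $\phi\in\mathcal{F}$ vanishes at both ends of each edge outside $\Gamma'$, so $L\phi$ can be computed in $\Gamma'$.

Repeatedly delete leaves of $\Gamma'$ that are not in $J$, and call the result $\Gamma''$. No deleted vertex is in $J\cup\Sigma$. So each $\phi\in\mathcal{F}$ is constant on each deleted tree, root included, and these trees lie in $U$. No component of $\Gamma''$ is a single vertex, since the tree attached to it would be a small component of $\Gamma$ inside $V_0$.

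Consider a path in $\Gamma''$ whose interior vertices lie outside $J$ and have degree $2$ in $\Gamma''$. Some $\phi\in\mathcal{F}$ is harmonic at all its interior vertices and is not identically zero on it. Indeed, if an interior vertex lies on a special cycle $C$ we take $f_C$, and otherwise any $\phi$ that is nonzero at an end of the first edge. The values of $\phi$ along the path form an arithmetic progression, so they vanish on at most one residue class of positions. The other interior vertices lie in $U$, and with their deleted trees they make the path thin.

By Lemma~\ref{lem:thin}, whp every component of $\Gamma''$ is therefore a cycle $C$ avoiding $J$. Suppose that $C$ is not special. Then only $F$ is nonzero on it, and $F$ is an arithmetic progression around $C$. It is not constant, since otherwise $C$ would lie in a small component of $\Gamma$. So $C$ gives a thin cycle, and $F$ vanishes at its branch vertices, which makes all arc lengths divisible by $p$. If $\lambda=\infty$, this contradicts Lemma~\ref{lem:thin}. Otherwise $|C\cup\Omega_C|$ is bounded in probability by the previous proof, so $C$ is special after all.

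Finally, a vertex of $U$ on one of these cycles has only deleted trees attached to it, so it is not a branch vertex. Hence $U\subseteq\bigcup_C\Omega_C$.
\end{proof}

\section{Bounding the corank}\label{sec:corank}

In this section we prove Proposition~\ref{prop:corank}, working over $\F$. By a diagonal argument, it suffices to show that the corank is whp at most $r_n$, for arbitrary sequences $q$ and $J$ as above and an arbitrary sequence $r_n\to\infty$.

Put $\theta_1=\lfloor\min\{r_n/2,\log n\}\rfloor$ and $\theta_2=\lfloor\sqrt{\theta_1}\rfloor$. Choose $i\in\{1,\dots,\theta_1\}$ and $j\in\{1,\dots,\theta_2\}$ uniformly. Let $P$ and $Q$ consist of $i$ and $j$ independent uniform vertices respectively. Define
\[
\HH(P,Q)=\{F: F=0\text{ on }P,\ MF=0\text{ outside }Q\}.
\]
Write $\HH=\HH(P,Q)$, and let $U$ be the union of the supports of its elements.

\begin{proposition}\label{prop:U}
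We have $|U\cap V_0|=o(n)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:corank} assuming Proposition~\ref{prop:U}]
In the kernel of $M$ on $V_0$, the functions vanishing on $P$ have codimension at most $\theta_1$ and are supported on $U\cap V_0$. By Proposition~\ref{prop:sparse}, whp they are supported on $\bigcup_C\Omega_C$. By Proposition~\ref{prop:cycles}, whp this set has at most $r_n/2$ elements.
\end{proof}

\subsection{Pinning}

For a tuple $\uu$ of vertices, let
\[
W_\uu(P,Q)=\big\{\big(F(u),MF(u)\big)_{u\in\uu}:F\in\HH(P,Q\cup\uu)\big\}.
\]
This space decreases with $P$ and increases with $Q$. We abbreviate it to $W_\uu$. For a single vertex, $W_u\subseteq\F^2$.

\begin{lemma}\label{lem:pin}
Fix $s$, and let $\uu$ be a uniform $s$-tuple of vertices of any graph on $n$ vertices. With probability $1-o(1)$, uniformly in the graph, $W_\uu=\bigoplus_{u\in\uu}W_u$ and $\dim W_u\leq1$ for all $u\in\uu$.
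\end{lemma}

\begin{proof}
Let $\varphi(i,j)\in[0,2]$ be the expectation of $\dim W_u(P,Q)$ for a uniform vertex $u$, given $i$ and $j$. It decreases in $i$ and increases in $j$. By telescoping, adding $s$ uniform vertices to $P$ changes $W_u$ with probability at most $2s/\theta_1$, and adding them to $Q$ changes it with probability at most $2s/\theta_2$. Whp the entries of $\uu$ are distinct and outside $Q$, and then
\[
\bigoplus_{u\in\uu}W_u\big(P\cup(\uu\setminus u),Q\big)\subseteq W_\uu\subseteq\bigoplus_{u\in\uu}W_u\big(P,Q\cup(\uu\setminus u)\big).
\]
This proves the first claim.

For the second, let $Q'$ be an independent copy of $Q$ with the same $j$. Since $\theta_2/\theta_1\to0$, whp
\[
W_u(P\cup Q',Q)=W_u(P,Q),\qquad W_u(P\cup Q,Q')=W_u(P,Q'),
\]
and $\{u\},Q,Q'$ are disjoint. Take $F\in\HH(P\cup Q',Q\cup\{u\})$ and $F'\in\HH(P\cup Q,Q'\cup\{u\})$. Because $M$ is symmetric,
\[
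\sum_v\big(F(v)MF'(v)-F'(v)MF(v)\big)=0,
\]
and all terms with $v\neq u$ vanish. So the term at $u$ vanishes too, and $W_u(P,Q)$ and $W_u(P,Q')$ cannot both equal $\F^2$. These two spaces are independent and identically distributed given $u$, $P$ and $j$. By Cauchy--Schwarz, $\PP[W_u=\F^2]^2=o(1)$.
\end{proof}

Call a pair $u,u'$ \emph{free} if $F\mapsto(F(u),F(u'))$ maps $\HH$ onto $\F^2$. On $U$, not being free is an equivalence relation. We call its classes \emph{rigid}.

\begin{lemma}\label{lem:free}
All but $o(n^2)$ pairs in $U$ are free, so the largest rigid class has $o(n)$ vertices. Only $o(n^2q)$ edges of $\Gamma$ are free.
\end{lemma}

\begin{proof}
If $u,u'\in U\setminus Q$ and $W_{(u,u')}=W_u\oplus W_{u'}$, then the pair is free. So the first claim follows from Lemma~\ref{lem:pin}.

For the second, take a uniform pair $u,u'$ and condition on it being an edge. The graph without this edge is within $o(1)$ of $G(n,q)$ in total variation, independently of the pair, so Lemma~\ref{lem:pin} applies to it. Whp, for every $F\in\HH$ the vector $(F(u),F(u')-F(u))$ then lies in the space $W_u$ of that graph, which has dimension at most $1$. So the edge is not free.
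\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:U} for $\lambda=\infty$]
If $|U|\geq\epsilon n$, we can split $U$ into two unions of rigid classes, each of size at least $\epsilon n/3$. By the Chernoff bound, whp any two disjoint sets of this size are joined by at least $\epsilon^2n^2q/10$ edges. All these edges are free, contradicting Lemma~\ref{lem:free}.
\end{proof}

For the rest of the section $\lambda<\infty$. Let $B$ be the set of vertices outside $U$ with a neighbour in $U$, and let $e(U,B)$ count the edges between $U$ and $B$. Let $n_*$ be the number of components of $\Gamma[U]$ adjacent to $B$, and let $n_2$ be the number joined to $B$ by exactly two edges. We show that $n_*$ is essentially at least $|B|$, and then that this forces $B$ to be small.

\subsection{A Hall-type inequality}

\begin{lemma}\label{lem:hall}
We have $|B|\leq n_*+o(n)$.
\end{lemma}

\begin{proof}
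Fix $\eta>0$ and a large integer $r$. We claim that whp there are no disjoint vertex sets $U',B'$ and function $F:U'\to\F^r$ such that:
\begin{enumerate}
\item every level set of $F$ has at most $2p^{-r}n$ elements;
\item $U'$ splits into at most $|B'|-\eta n$ connected sets, each mapped by $F$ into a line through the origin;
\item every $b\in B'$ has a neighbour in $U'$, and $F$ sums to zero over its neighbours in $U'$.
\end{enumerate}
Whp $\Gamma$ has at most $\lambda n$ edges. Fix $U'$ and $B'$, and reveal $\Gamma[U']$. There are at most $2^{\lambda n}$ partitions into connected sets, so at most $2^{\lambda n}p^np^{r(|B'|-\eta n)}$ functions satisfy (2). Fix one that also satisfies (1). For $b\in B'$, let $\sigma_b$ be the sum in (3). If $b$ satisfies (3) and is adjacent to $u\in U'$, then deleting the edge $bu$ makes this sum $-F(u)$. So $b$ satisfies (3) with probability at most
\[
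\frac q{1-q}\sum_{u\in U'}\PP[\sigma_b=-F(u)]\leq\frac q{1-q}\,2p^{-r}n\leq4\lambda p^{-r},
\]
independently over $b$. The union bound is $(3\cdot2^\lambda p\cdot4\lambda)^np^{-r\eta n}$, which tends to $0$ for large $r$. This proves the claim.

Let $U'$ be the union of the components of $\Gamma[U]$ adjacent to $B$, and let $B'=B\setminus Q$. Choose $F$ uniformly from $\HH^r$. Its value at each vertex of $U$ is uniform in $\F^r$, and its values at a free pair are independent. By Lemma~\ref{lem:free} and Chebyshev's inequality, whp some such $F$ satisfies (1). It satisfies (3) because $F$ and $MF$ vanish on $B'$. Deleting the $o(n)$ free edges splits $U'$ into at most $n_*+o(n)$ connected sets, each inside a rigid class. Since (2) must fail, $n_*+o(n)>|B'|-\eta n$.
\end{proof}

\subsection{Local statistics}

Call $u$ \emph{active} if $W_u$ is the line spanned by $(1,-1)$, and \emph{grounded} if it is the line spanned by $(0,1)$. Let $y/\lambda$ and $\gamma$ be the proportions of active and grounded vertices. These are random variables. Put $t=1-e^{-y}$.

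\begin{lemma}\label{lem:local}
We have $\gamma=t+o(1)$ and $y\leq\xi/2+o(1)$. For every continuous $\psi:[0,\lambda]\to[0,1]$,
\begin{align*}
\E[\psi(y)|B|]&=n\,\E[\psi(y)(t-ye^{-y})]+o(n),\\
\E[\psi(y)e(U,B)]&=n\,\E[\psi(y)yt]+o(n),\\
\E[\psi(y)|U|]&\leq n\,\E[\psi(y)e^{-y}]+o(n),\\
\E[\psi(y)n_2]&\leq n\,\E[\psi(y)\lambda\mu t^2/2]+o(n).
\end{align*}
\end{lemma}

\begin{proof}
\emph{Removing a bounded set.} Let $T$ be a uniform set of vertices of a fixed size. A minus sign marks objects defined in $\Gamma^-=\Gamma-T$. Whp $T$ avoids $P\cup Q\cup J$, and the edges leaving $T$ end at distinct vertices. These form a tuple $\uu$ whose length is bounded in probability. Given its length, $\uu$ is uniform and independent of $\Gamma^-$, so Lemma~\ref{lem:pin} applies to $\Gamma^-$ and $\uu$.

The lemma also applies to $\uu$ together with one more uniform vertex $v$, and its conclusion then gives $W_v=W^-_v$. Indeed, $W_v$ lies in the projection of $W^-_{\uu\cup v}$ to $v$, which is $W^-_v$. Conversely, each element of $W_v^-$ is realized by a function with $F=M^-F=0$ on $\uu$, and we may extend this function by zero on $T$. Consequently $(y,\gamma)=(y^-,\gamma^-)+o(1)$. All of this remains true conditionally on $\Gamma[T]$ and on the number of edges leaving each vertex of $T$.

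\emph{One vertex.} Take $T=\{w\}$. Whp the restrictions of elements of $\HH$ to $\{w\}\cup\uu$ are exactly the solutions of
\begin{equation}\label{eq:star}
\big(F(u),F(w)-F(u)\big)\in W_u^-\quad(u\in\uu),\qquad\sum_{u\in\uu}\big(F(w)-F(u)\big)=0.
\end{equation}
The space $W_w$ is obtained by omitting the last equation and recording $F(w)$ and the sum. If $u$ is active in $\Gamma^-$, its condition says that $F(w)=0$ and leaves $F(u)$ arbitrary. Otherwise, since $\dim W_u^-\leq1$, it makes $F(u)$ a fixed multiple of $F(w)$.

Let $A$ be the number of neighbours of $w$ that are active in $\Gamma^-$. From \eqref{eq:star} we read off the following.
\begin{itemize}
\item $w$ is grounded if and only if $A\geq1$.
\item If $w\in U$, then $A=0$.
\item $w\in B$ if and only if $A\geq2$, and then $w$ has exactly $A$ neighbours in $U$.
\end{itemize}
Given $\Gamma^-$, $P$ and $Q$, the variable $A$ is asymptotically Poisson with mean $y^-$. Since degrees are uniformly integrable, the first three displayed estimates follow. Likewise $\E[\chi(y,\gamma)(\gamma-t)]=o(1)$ for every continuous $\chi$. Taking $\chi=\gamma-t$ gives $\gamma=t+o(1)$.

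\emph{The bound on $y$.} A vertex in a tree component avoiding $P\cup Q\cup J$ has $W_u$ spanned by $(1,0)$, so it is neither active nor grounded. Hence $y/\lambda+\gamma\leq\rho+o(1)$, that is, $y+\lambda t\leq\xi+o(1)$. The function $y+\lambda(1-e^{-y})$ is strictly increasing. By \eqref{eq:dual} and concavity, its value at $\xi/2$ is at least $\xi$. So $y\leq\xi/2+o(1)$.

\emph{Components with two boundary edges.} At most $n/s$ components of $\Gamma[U]$ have more than $s$ vertices. For fixed $s$, only $o(n)$ of the others meet $Q\cup J$, contain a cycle, or send two edges to the same vertex. So consider a tree component $T$ of bounded size avoiding $Q\cup J$, with boundary edges $uz$ and $u'z'$, where $u,u'\in T$ and $z\neq z'$.

Each $F\in\HH$ is constant on the trees hanging from the path from $u$ to $u'$. Along $z,u,\dots,u',z'$ it is an arithmetic progression that begins and ends with $0$. Since $T\subseteq U$, the path from $u$ to $u'$ has exactly $p-1$ vertices. Taking $F$ with $F(u)\neq0$ gives $(F(z),M^-F(z))=(0,F(u))$. So if Lemma~\ref{lem:pin} holds for $\Gamma^-$ and $(z,z')$, then $z$ is grounded in $\Gamma^-$, and so is $z'$.

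Fix a labelled tree $T$ with marks $u,u'$. The probability that it is induced in $\Gamma$ is $(1+o(1))q^{|T|-1}$. Given $\Gamma^-$, the probability that its only outgoing edges join $u$ and $u'$ to grounded vertices is at most $e^{-\lambda|T|}(\lambda\gamma^-)^2+o(1)$. If $u=u'$, we count the two edges here with an order. The marked tree is a sequence of $p-1$ rooted trees, and their generating function at $\lambda e^{-\lambda}$ is $\mu$. Each component is counted twice. Letting $s\to\infty$, we get
\[
\E[\psi(y)n_2]\leq\frac{n}{2\lambda}\,\mu^{p-1}\,\E[\psi(y)(\lambda\gamma)^2]+o(n),
\]
which implies the last estimate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:U} for $\lambda<\infty$]
Suppose that a component $T$ of $\Gamma[U]$ avoids $Q\cup J$ and has exactly one boundary edge $uz$, with $u\in T$. Summing $LF=0$ over $T$ gives $F(u)=0$ for all $F\in\HH$, which is impossible. Hence
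\[
n_*\leq\tfrac13\big(e(U,B)+n_2\big)+o(n),\qquad n_*\leq|U|.
\]
Choose a continuous $\psi$ with values in $[0,1]$ that equals $1$ for $y\leq1.15$ and $0$ for $y\geq1.2$. Lemma~\ref{lem:hall} gives
\[
|B|\leq\tfrac13\psi(y)\big(e(U,B)+n_2\big)+(1-\psi(y))|U|+o(n).
\]
By \eqref{eq:dual} and $y\leq\xi/2+o(1)$, we have $\lambda\mu\leq(y/\sinh y)^2+o(1)$. Taking expectations and applying Lemma~\ref{lem:local}, we find $\E[\Psi(y)]\leq o(1)$, where
\[
\Psi(y)=t-ye^{-y}-\psi(y)\Big(\frac{yt}3+\frac16\Big(\frac{yt}{\sinh y}\Big)^2\Big)-(1-\psi(y))e^{-y}.
\]
This function is continuous and vanishes at $0$. By Lemma~\ref{lem:ineq} it is positive for $y>0$. Therefore $y=o(1)$, and so $e(U,B)=o(n)$.

We now use a theorem of Luczak and McDiarmid \cite{LM}, in the form \cite[Theorem 3.9]{BJR}. For each $\epsilon>0$ there is $\eta>0$ such that whp every graph obtained from $\Gamma$ by deleting at most $\eta n$ edges has a component with at least $(\rho-\epsilon)n$ vertices. Delete the free edges and the edges between $U$ and $B$. There remains a component inside $V_0$ with $(\rho-o(1))n$ vertices. It is either disjoint from $U$ or contained in a rigid class, and Lemma~\ref{lem:free} excludes the second case.
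\end{proof}

\section{Computing on the good subset}\label{sec:good}

In this section we prove Proposition~\ref{prop:good}.

\subsection{Hubs}

Fix $K$ and $N$. In $G(n,q)$, call $K+1$ fixed vertices \emph{hubs} and number them $0,\dots,K$. Let $\Gamma$ be the graph induced on the other vertices, and let $J^*$ be a fixed set of $N$ of them. Choose independent uniform labels $x_i\in\{0,\dots,K\}$ for $i\in J^*$, and independent uniform bits $\omega_1,\dots,\omega_K$. Form $\Gamma^+$ by joining each $i\in J^*$ to hub $x_i$, and joining hub $l$ to hub $0$ whenever $\omega_l=1$.

The added edges form a forest of bounded size. Adding a uniformly placed copy of a fixed forest reweights $G(n,q)$ by the number of copies divided by its mean. This ratio tends to $1$ in $L^2$, since $nq$ is bounded below \cite[Section 3.1]{JLR}. This proves part (1) of the proposition.

Whp the original graph has at most $\frac12\log^2n$ edges at hubs, and their other ends are distinct vertices of $\Gamma$ outside $J^*$. We condition on such a set of edges. Let $J$ consist of these other ends and $J^*$, and let $x_i$ denote the hub adjacent to $i$ for every $i\in J$. Whp the following holds:
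\begin{itemize}
\item[$(*)$] the sets $C\cup\Omega_C$ are disjoint from each other and from $J$, the vertices of $J\setminus V_0$ lie in distinct tree components of $\Gamma$, and $|V_0|$ exceeds the total size of these trees and the size of every other component.
\end{itemize}

Let $C_1,\dots,C_k$ be the special cycles of $\Gamma$, and write $f_j,h_j,\Omega_j$ for the associated objects. Let $v_j$ be the second vertex of the first arc of $C_j$, so that $f_j(v_j)=1$. Put $V_1=V_0\setminus\{v_1,\dots,v_k\}$. Let $M_1$ be the restriction of $M$ to $V_1$, and let $H$ be the matrix with columns $h_j|_{V_1}$.

\subsection{The good event}

\begin{definition}
For $P,I\subseteq J$, we say that $P$ \emph{controls} $I$ if $(0,0)$ is the only pair $(c,F)\in\F^k\times\F^{V_1}$ such that $M_1F+Hc=0$ outside $I$ and $F=0$ on $P\cap V_1$.
\end{definition}

\begin{lemma}\label{lem:control}
Given $\epsilon>0$ and $i\geq0$, there is $\theta$, independent of $K$ and $N$, with the following property. If $I,P\subseteq J^*$ are disjoint sets of sizes $i$ and $\theta$, then for large $n$ the set $P$ controls $I$ with probability at least $1-\epsilon$.
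\end{lemma}

\begin{proof}
Let $\mathcal{N}$ be the space of $F:V_0\to\F$ such that $(L+\Diag(\mathbf{1}_{J\setminus P}))F=0$ outside $I\cup\Sigma$. By Propositions~\ref{prop:cycles} and~\ref{prop:corank}, $\dim\mathcal{N}\leq r$ with probability at least $1-\epsilon/3$, where $r$ does not depend on $K$, $N$ or $\theta$. By symmetry we may regard $P$ as a uniform set outside $J\setminus P$, chosen after $\mathcal{N}$. Choose $\theta$ with $p^r(1-\delta/2)^\theta\leq\epsilon/3$. Then, except with probability $2\epsilon/3$, every $F\in\mathcal{N}$ vanishing on $P$ has support of size at most $\delta|\Gamma|$. By Proposition~\ref{prop:sparse}, whp every such $F$ is supported on $\bigcup_j\Omega_j$.

Now let $(c,F)$ be as in the definition, and set $F(v_j)=0$. Then $F\in\mathcal{N}$, so $F=\sum_jF_j$ with $F_j$ supported on $\Omega_j$. By $(*)$, the vector $LF_j+c_jh_j$ vanishes away from $v_j$. Its entries sum to zero, so it vanishes everywhere.

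Choose an arc of $C_j$ whose length $\ell_i$ is such that $\ell_i/d$ is prime to $p$, where $d$ is the gcd of the arc lengths. Let $f'$ agree with $f_j$ on this arc and its hanging trees, and vanish elsewhere. Then $Lf'\equiv0\pmod p$ on $\Omega_j$, so in $\F$,
\[
0=\langle F_j,Lf'\rangle=-c_j\langle h_j,f'\rangle=-c_j(\ell_i-1)\ell_i/d.
\]
Hence $c_j=0$. Now $F_j$ is harmonic, so it is an arithmetic progression around $C_j$ and is constant on the hanging trees. It vanishes at $v_j$ and at the preceding branch vertex, so $F_j=0$.
\end{proof}

Choose $k_0$ and $\theta_0$ such that each of the events ``$k\leq k_0$'' and ``a given set $I_0$ of size $\theta_0$ controls $\emptyset$'' has probability at least $1-\epsilon/5$ for large $n$. Put $s_0=k_0+\theta_0$. It is important that $s_0$ does not depend on $K$ or $N$.

Given an integer $m$, choose $I\supseteq I_0$ so large that $|(I\setminus I_0)\cap V_0|\geq m$ with probability at least $1-\epsilon/5$. Then choose disjoint sets $P_1,\dots,P_m$ outside $I$, each controlling $I$ with probability at least $1-\epsilon/(5m)$. Let $J^*=I\cup P_1\cup\dots\cup P_m$. We define $\EE$ to be the intersection of all these events with $(*)$ and with the event on the edges at hubs. This proves part (2).

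From now on we fix $\Gamma$ and $J$ in $\EE$. The remaining randomness consists of $(x_i)_{i\in J^*}$ and the bits $\omega_l$.

\subsection{A presentation of bounded size}

Except with probability $(K+1)(\frac K{K+1})^m$, every hub has a neighbour in $V_0$. The largest component of $\Gamma^+$ then consists of $V_0$, the hubs, and some trees hanging from hubs. Deleting those trees does not change the sandpile group. We take the Laplacian of what remains, remove the row and column of hub $0$, and replace the basis vector at each $v_j$ by $f_j$. By \eqref{eq:fC}, the resulting symmetric matrix is
\[
-\Lambda+D\begin{bmatrix}E&H^T&0\\H&M_1&-A\\0&-A^T&\Delta\end{bmatrix}D.
\]
Here $\Lambda$ and $D$ are built from the types of the $C_j$ and padded to the right size. The matrix $E$ is integral and diagonal, and depends only on these types. We have $A_{il}=1$ if $i\in J\cap V_0$ and $x_i=l$, and $A_{il}=0$ otherwise. The matrix $\Delta$ is diagonal with $\Delta_{ll}=\omega_l+\sum_iA_{il}$.

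Since $I_0$ controls $\emptyset$, there is $V_3\subseteq I_0\cap V_1$ such that restriction to $V_3$ is an isomorphism from the kernel of $M_1$ modulo $p$ onto $\F^{V_3}$. The columns indexed by $V_2=V_1\setminus V_3$ then form a basis of the column space modulo $p$. As $M_1$ is symmetric, its restriction to $V_2$ is invertible over $\Z_p$. Let $g$ be the inverse, extended by zero to $V_1\times V_1$.

Eliminating the rows and columns in $V_2$ shows that
\begin{equation}\label{eq:schur}
(S_{\Gamma^+})_p\cong\Coker\Big(-\Lambda+D\begin{bmatrix}Z_0&Y^T\\Y&X\end{bmatrix}D\Big).
\end{equation}
The block $Z_0$ depends only on $\Gamma$ and $J$. It is indexed by $\{1,\dots,k\}\sqcup V_3$, a set of size $s\leq s_0$. The other blocks are
\[
X=\Delta-A^TgA,\qquad Y=-A^T\Phi,
\]
where $\Phi$ has columns $\Phi_j=-gh_j$ for $j\leq k$ and $\Phi_v=e_v-gM_1e_v$ for $v\in V_3$.

\subsection{Characters}

\begin{lemma}\label{lem:char}
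For fixed $K$, the law of $(Y,X)$ modulo $p^a$ tends to the uniform law, with $X$ symmetric, as $m\to\infty$. The convergence is uniform in $n$ and over $\EE$.
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/p^a}$. The group of pairs $(Y,X)$ has bounded order. So it suffices to show that the expectation of each nontrivial character
\[
\zeta^{\sum_{l,\alpha}\sigma_{l\alpha}Y_{l\alpha}+\sum_{l\leq l'}\tau_{ll'}X_{ll'}}
\]
tends to $0$, where the coefficients lie in $R$. Define a symmetric function $\beta$ on $\{0,\dots,K\}^2$ by $\beta(l,l')=\tau_{ll'}$ for $1\leq l<l'$, $\beta(l,l)=2\tau_{ll}$ for $l\geq1$, and $\beta(0,\cdot)=0$. The exponent is
\[
-\sum_{\substack{i<j\\i,j\in J\cap V_0}}g(i,j)\beta(x_i,x_j)+\sum_l\tau_{ll}\omega_l
\]
plus terms that each depend on a single $x_i$. There is $c_0=c_0(K,R)>0$ such that $|\E\,\zeta^{\phi(x_i)}|\leq1-c_0$ for every nonconstant $\phi:\{0,\dots,K\}\to R$ and $i\in J^*$.

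\emph{Case 1: $\tau=0$.} Choose $l$ with $\sigma_{l\cdot}\neq0$, and write $\sigma_{l\cdot}=p^u\sigma'$ with $u<a$ and $\sigma'\not\equiv0\pmod p$. Let $F=\Phi\sigma'$ and $c=(\sigma'_1,\dots,\sigma'_k)$. Then $F=\sigma'$ on $V_3$, so $(c,F)$ is nonzero modulo $p$. Also $M_1F+Hc=0$ outside $V_3\subseteq I$. Hence each of $P_1,\dots,P_m$ contains a vertex $i$ with $F(i)\not\equiv0\pmod p$. The expectation is a product over vertices, and the term of such an $i$ takes different values at $x_i=0$ and $x_i=l$. So the expectation has modulus at most $(1-c_0)^m$.

\emph{Case 2: $\tau\neq0$ and $\beta=0$.} Then $p=2$ and some $\tau_{ll}=2^{a-1}$. Averaging over $\omega_l$ gives $0$.

\emph{Case 3: $\beta\neq0$.} Choose $I_2\subseteq(I\setminus I_0)\cap V_0$ of size $m$. If $b$ is a nonzero vector over $\F$ supported on $I_2$, then $F=gb$ is nonzero and $M_1F=0$ outside $I$. So $F$ does not vanish on $P_1\cap V_1$. Hence there is $I_1\subseteq P_1\cap V_1$ of size $m$ such that the $I_1\times I_2$ submatrix $g'$ of $g$ is invertible modulo $p$.

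Condition on the bits $\omega_l$ and on all labels outside $I_1\cup I_2$. Let $(x'_j)_{j\in I_2}$ be an independent copy of $(x_j)_{j\in I_2}$. By Cauchy--Schwarz in the labels on $I_1$, the squared modulus of the expectation is at most
\[
\E_{(x_j),(x'_j)}\prod_{i\in I_1}\Big|\E_{x_i}\,\zeta^{\sum_{j\in I_2}g(i,j)(\beta(x_i,x_j)-\beta(x_i,x_j'))}\Big|.
\]
Fix $l$ with $\beta(l,\cdot)\neq0$, and put $w_j=\beta(l,x_j)-\beta(l,x'_j)$. Comparing $x_i=0$ with $x_i=l$ shows that the $i$th factor is at most $1-c_0$ whenever $(g'w)_i\neq0$. The $w_j$ are independent, and each takes any given value with probability at most $K/(K+1)$. Since $g'$ is invertible, the displayed quantity is at most
\[
(1-c_0)^{\sqrt m}+(mp^a+1)^{\sqrt m}\Big(\frac K{K+1}\Big)^m,
\]
where the second term bounds the probability that $g'w$ has at most $\sqrt m$ nonzero entries. This tends to $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
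Only part (3) remains. Multiply the matrix in \eqref{eq:schur} by $-1$ and reduce it modulo $p^a$. By Lemma~\ref{lem:char}, we may treat $(Y,X)$ as uniform, at a cost that tends to $0$ as $m\to\infty$.

By Lemma~\ref{lem:corner}, we may then replace the upper left block by the direct sum of a $k\times k$ zero block and an identity block of size $s-k$. Eliminating the identity block leaves a matrix of the same form with $s=k$, in which $(Y,X)$ is again uniform. Another application of Lemma~\ref{lem:corner} makes the upper left block uniform, and we have reached $\MM_K$. These replacements have a cost that tends to $0$ as $K\to\infty$, for fixed $s_0$. So it suffices to take first $K$ and then $m$ large.
\end{proof}

\section{Raw moments diverge to infinity}\label{sec:raw}

The restriction to a good subset cannot be avoided in a computation of moments.

\begin{proposition}
If $nq\to\lambda\in(1,\infty)$, then for all large $r$ the moment $\E\,|\Hom(S_{G(n,q)},\F^r)|$ grows exponentially in $n$.
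\end{proposition}

\begin{proof}
Let $b$ be the largest even integer with $n':=b+\frac{3b}2(p-1)\leq n$. Take a connected cubic graph on $b$ vertices, subdivide every edge into $p$ edges, and add $n-n'=O(1)$ isolated vertices. The result has $n'+b/2$ edges. There are $b^{3b/2}e^{O(b)}$ labelled connected cubic graphs on $b$ vertices, and $(n'-b)!$ ways to place the subdividing vertices. So we obtain at least $n^{n'+b/2}e^{-O(n)}$ graphs, and $G(n,q)$ is one of them with probability at least $e^{-O(n)}$.

Each $\F$-valued circulation on the cubic graph is the gradient of a harmonic function on the subdivision that vanishes at the $b$ original vertices. So the sandpile group has $p$-rank at least $b/2$. The moment is therefore at least $e^{-O(n)}p^{rb/2}$, where the implied constant does not depend on $r$.
\end{proof}

\section{Lemmas}

\begin{lemma}\label{lem:ineq}
Let $t=1-e^{-y}$. Then
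\[
t-ye^{-y}>e^{-y}\quad\text{for }y\geq1.15,\qquad t-ye^{-y}>\frac{yt}3+\frac16\Big(\frac{yt}{\sinh y}\Big)^2\quad\text{for }0<y\leq1.2.
\]
\end{lemma}

\begin{proof}
The first inequality says that $e^y>2+y$, and it follows from $e^{1.15}>3.15$. For the second, use $t/\sinh y=2/(1+e^y)$ and multiply by $3e^y/y^2$. It becomes
\[
\frac12-\frac1{1+\cosh y}>\sum_{j\geq4}\frac{j-3}{j!}\,y^{j-2}.
\]
The left side is at least $y^2/(8+2y^2)>y^2/11$. The ratio of consecutive coefficients on the right is at most $2/5$. So the right side is at most $y^2/(24(1-2y/5))<y^2/12$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $Z_0$ be a fixed symmetric $s\times s$ matrix over $R=\Z/p^a\Z$. Let $Y$ be a uniform $K\times s$ matrix and $X$ an independent uniform symmetric $K\times K$ matrix, and put
\[
Z=\begin{bmatrix}Z_0&Y^T\\Y&X\end{bmatrix}.
\]
Let $\Lambda$ and $D$ be diagonal matrices whose last $K$ diagonal entries are $0$ and $1$ respectively. Replacing $Z$ by a uniform symmetric matrix changes the law of $\Coker(\Lambda+DZD)$ by at most $|R|^{s^2}(1-|R|^{-s})^{K/2}$ in total variation.
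\end{lemma}

\begin{proof}
Let $C$ be an independent uniform $K\times s$ matrix, let $D_0$ be the upper left block of $D$, and put
\[
O=\begin{bmatrix}1&0\\C&1\end{bmatrix},\qquad O'=\begin{bmatrix}1&0\\CD_0&1\end{bmatrix}.
\]
Then $DO'=OD$ and $O'^T\Lambda O'=\Lambda$. So replacing $Z$ by $O^TZO$ does not change the cokernel. With $Y'=Y+XC$, we have
\[
O^TZO=\begin{bmatrix}Z_0+C^TY'+Y'^TC-C^TXC&Y'^T\\Y'&X\end{bmatrix},
\]
and $Y',X,C$ are independent and uniform.

Let $\chi$ be a nontrivial character of the group of symmetric $s\times s$ matrices. Let $\hat\chi$ be its expectation on the upper left block, conditionally on $(Y',X)$. Expand $|\hat\chi|^2$ using two independent copies $C,C'$ with rows $c_l,c_l'$. Averaging over the diagonal entries of $X$ gives zero unless $\chi(c_l^Tc_l)=\chi(c_l'^Tc_l')$ for every $l$. The matrices $c^Tc$ generate the group, so $c\mapsto\chi(c^Tc)$ is not constant. Hence $\E|\hat\chi|^2\leq(1-|R|^{-s})^K$. Summing $\E|\hat\chi|$ over the at most $|R|^{s^2}$ characters bounds the distance from $O^TZO$ to the uniform law.
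\end{proof}

\end{document}
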